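\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{On the extremal periods of integer tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G(D)$ be the largest least period of a tiling of the integers by a set $A$ of diameter at most $D$. Let $F(D)$ be the same maximum over tilings whose least period has the same prime factors as $|A|$. {\L}aba and Zakharov proved that $F(D)\leq\exp(c(\log D)^2/\log\log D)$. We determine both functions exactly for all large $D$, in terms of an extremal problem for disjoint residue classes. We deduce an asymptotic formula for $G(D)$ with a power-saving error term, prove that every tile attaining $G(D)$ is a direct sum of arithmetic progressions, and show that $F(D)=G(D)D^{-1/4+o(1)}$. We also find the asymptotics of the longest period for tiles of any fixed cardinality.

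MSC subject codes: 05B45, 11B75, 52C22.
\end{abstract}

\maketitle

\section{Introduction}

Let $A\subset\ZZ$ be finite. We write $A\oplus T=\ZZ$, and speak of a tiling by $A$, if the translates $A+t$ with $t\in T$ partition the integers. The set $T$ is then periodic \cite{New}. We are interested in how large its least period $M$ can be when $\diam(A)=\max(A)-\min(A)$ is at most $D$.

\begin{definition}
Let $G(D)$ be the maximum of $M$ over all tilings with $\diam(A)\leq D$. Let $F(D)$ be the maximum over those in which $M$ has the same prime factors as $|A|$, and $G_n(D)$ the maximum over those with $|A|=n$.
\end{definition}

Newman's argument gives $G(D)\leq 2^D$, and Bir\'o \cite{Biro} lowered this to $\exp(D^{1/3+o(1)})$. Kolountzakis \cite{Kol} showed that $G(D)\gg D^2$, and Steinberger \cite{St} found periods as large as $\exp((\log D)^2/4\log\log D)$. Greenfeld and Tao \cite{GT} proved that $G_n(D)$ grows at most polynomially. When $|A|$ is a prime power, all possible periods were found by Hu, Wang, Wang and Zhu \cite{HWWZ}. For the restricted problem, {\L}aba and Zakharov \cite{LZ} proved that
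\begin{equation}\label{LZ}
F(D)\leq \exp(c(\log D)^2/\log\log D),
\end{equation}
and gave examples with $M\geq D^{3/2-\epsilon}$. They also observed that, under the Coven-Meyerowitz conjecture, every tile has \emph{some} tiling of period at most $2D$; see \cite{TZ} for the sharp constant. That conjecture has since been proved by Prajapati \cite{Pr}.

We will determine $F(D)$ and $G(D)$ for all large $D$. Throughout, $p,q,r,\ell$ are primes, $v_p$ is the $p$-adic valuation, and $\omega(n)$ and $\rad(n)$ are the number and the product of the distinct prime factors of $n$. We write $p_j$ for the $j$-th prime, $P_d=p_1\cdots p_d$, and $[k]=\{0,\dots,k-1\}$. The scale of the problem is set by
$$
H(D):=\max_{d\geq 1}\ P_d\left(\frac{D}{d^2P_d}\right)^d .
$$

\begin{definition}
Let $n\geq2$. An {\em $n$-system} is a family $Q=(Q_p)_{p|n}$ of positive integers such that

\smallskip
(S1) there are pairwise disjoint residue classes $z_p+Q_p\ZZ$, $p|n$;

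\smallskip
(S2) $v_p(Q_p)\leq v_p(Q_q)$ for all $p,q|n$.

\smallskip\noindent
Its {\em length} is $n\sum_{p|n}(1-1/p)Q_p$, and its {\em period} is $n\lcm(Q_p:p|n)$.
\end{definition}

Multiplying each $Q_p$ by $n/\rad(n)$ gives a $\rad(n)$-system with the same length and period. Our first theorem therefore identifies all least periods above $H(D)D^{-1/2+\epsilon}$.

\begin{theorem}\label{structure}
(i) Let $Q$ be an $n$-system with $n$ squarefree. The $n$-element set
\begin{equation}\label{box}
A=\bigoplus_{p|n}\frac{nQ_p}{p}\,[p],
\end{equation}
whose diameter is the length of $Q$, has a tiling whose least period is the period of $Q$.

(ii) Let $\epsilon>0$ and $D\geq D_0(\epsilon)$. Suppose that $|A|=n$, $\diam(A)\leq D$, and $A$ has a tiling with least period $M\geq H(D)D^{-1/2+\epsilon}$. Then $M$ is the period of an $n$-system $Q$ of length at most $D$, in which no $Q_p$ divides the least common multiple of the others. Moreover, $A$ contains a translate of $\bigoplus_{p|n}C_p$ for some $p$-element sets $C_p\subset (nQ_p/p)\ZZ$.
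\end{theorem}

For $n\geq 2$ and $d=\omega(n)$, let
$$
\lambda(n)=\min_Q\frac{\prod_{p|n} Q_p}{\lcm(Q_p:p|n)},\qquad
\kappa(n)=\frac{n^2}{\varphi(n)\,\lambda(n)\,(nd)^d},
$$
where $Q$ ranges over $n$-systems. We have no closed formula for $\lambda(n)$, but we will see that it is found by a finite search and equals $d^d\exp(-O(\sqrt{d\log d}))$.

\begin{theorem}\label{unrestricted}
(i) For all large $D$, $G(D)$ is the largest period of a system of length at most $D$, and every tile attaining $G(D)$ is a translate of a set (\ref{box}) with $n$ squarefree. Furthermore,
$$
G(D)=\big(1+O(D^{-1/3})\big)\max_{n\geq2}\kappa(n)D^{\omega(n)}=H(D)\exp\big(O(\sqrt{\log D})\big).
$$

(ii) For every fixed $n\geq 2$, we have $G_n(D)\sim\kappa(n)D^{\omega(n)}$ as $D\to\infty$.
\end{theorem}

For example, $\lambda(6)=2$, so that $G_6(D)\sim D^2/16$. The next result is the sharp form of (\ref{LZ}).

\begin{theorem}\label{restricted}
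For all large $D$, $F(D)$ is the largest period of an $n$-system of length at most $D$, with $n$ arbitrary, such that all prime factors of the $Q_p$ divide $n$. Furthermore,
$$
F(D)=H(D)D^{-1/4+o(1)}=G(D)D^{-1/4+o(1)}.
$$
\end{theorem}

Since $\log H(D)\sim(\log D)^2/4\log\log D$, the effect of the condition on prime factors cannot be seen in the leading term of $\log F(D)$. Theorem \ref{restricted} says that it costs a factor of $D^{1/4+o(1)}$.

The construction in Theorem \ref{structure} (i) uses the column shifts of Szab\'o \cite{Sz}, which also underlie the examples in \cite{Kol,St,LZ}. Most of our work goes into the converse: a very long period forces $A$ to contain a product set, and forces $T$ to contain disjoint columns, one for each prime factor of $|A|$. We start from the slab reduction of {\L}aba and Londner \cite{LL1,LL2}, which becomes available for every tiling through the stripe argument of \cite{Pr}. The same tools give a formula for the least common period of all tilings by a given tile; see Section \ref{sec-common}.

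\section{Slabs and cyclotomic divisors}

For finite $A,B\subset\ZZ$, we write $A\oplus B=\ZZ_M$ if $A\oplus B\oplus M\ZZ=\ZZ$. We write $\Phi_s|A$ if $\sum_{a\in A}X^a$ vanishes at the primitive $s$-th roots of unity, and let $S_A$ be the set of prime powers $s>1$ with this property. We recall from \cite[Lemmas 1.3 and 2.1]{CM} that $A\oplus B=\ZZ_M$ if and only if $|A||B|=M$ and each $\Phi_s$ with $1<s|M$ divides $A$ or $B$. In that case $S_A$ and $S_B$ partition the prime powers dividing $M$, and $S_A$ contains exactly $v_p(|A|)$ powers of $p$. An \emph{$S_A$-product} is a product, possibly empty, of pairwise coprime elements of $S_A$.

Given a factorization $M=mN$ with $(m,N)=1$, we identify $\ZZ_M$ with $\ZZ_m\times\ZZ_N$. For $x\in\ZZ_m$, let $A_x$ be the image in $\ZZ_N$ of $\{a\in A:a\equiv x \bmod m\}$, viewed as an element of the group ring $\ZZ[\ZZ_N]$.

A \emph{$p^j$-slab} of $A$ is a set $\{a\in A: a\bmod p^j\in\Sigma\}$, where $\Sigma\subset\ZZ_{p^j}$ is any complete set of representatives modulo $p^{j-1}$. Note that $A$ is a disjoint union of $p$ slabs. The proof of the following lemma is the stripe argument of Prajapati \cite{Pr}, applied to the highest $p$-adic digit in place of the lowest.

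\begin{lemma}\label{slab}
Let $A\oplus B=\ZZ_M$, where $M=p^jN$, $p\nmid N$ and $p^j\in S_A$. Then $A_xB_y=A_{x'}B_y$ for all $x,x',y\in\ZZ_{p^j}$ with $x\equiv x'\bmod p^{j-1}$. Moreover, $A'\oplus B=\ZZ_{M/p}$ for every $p^j$-slab $A'$ of $A$.
\end{lemma}

\begin{proof}
Let $I,J\subset\ZZ_{p^j}$ be classes modulo $p^{j-1}$. For any character $\chi$ of $\ZZ_N$, the polynomial $\Phi_{p^j}$ is irreducible over $\mathbb Q(\chi)$, so it divides $\sum_x\chi(A_x)X^x$ or $\sum_y\chi(B_y)X^y$. Hence $\chi(A_x)$ is constant on $I$ or $\chi(B_y)$ is constant on $J$. It follows that
$$
(A_x-A_{x'})(B_y-B_{y'})=0\qquad(x,x'\in I,\ y,y'\in J).
$$
Thus, for $h\in\ZZ_N$, the matrix $((A_xB_y)(h))_{x\in I,y\in J}$ is a function of $x$ plus a function of $y$. Its entries are $0$ or $1$, so one of these functions is constant. Each diagonal $x+y=z$ contains at most one $1$. The matrix is therefore zero, the indicator of one row ($x$ fixed), or the indicator of one column. Let $U_{IJ}$ and $V_{IJ}$ be the sets of $h$ giving a row and a column, respectively.

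Put $A_I=\sum_{x\in I}A_x$ and $B_J=\sum_{y\in J}B_y$. For $x\in I$ and $y\in J$ we have
$$
A_IB_y\equiv U_{IJ},\qquad A_xB_J\equiv V_{IJ},\qquad A_IB_J\equiv0\pmod p.
$$
Hence $U_{IJ}V_{I'J'}\equiv 0$ for any four classes. For a class $Z$, let $U_Z=\sum_{I+J=Z}U_{IJ}$, and define $V_Z$ similarly. Then $U_ZV_{Z'}\equiv0$, and $U_Z+V_Z=\one$, the indicator of $\ZZ_N$. So $U_Z^2$, and with it $U_Z^p$, is a multiple of $\one$ modulo $p$. But $U_Z^p$ is congruent to the dilate of $U_Z$ by the unit $p$. Hence $U_Z$ is $0$ or $\one$. Since $\one\cdot\one=N\one\not\equiv0$, either all $U_Z$ vanish or all $V_Z$ vanish. In the second case $|B_y|$ would be constant on each $J$, contrary to $p^j\notin S_B$. This proves the first claim.

Consequently, the multiset $A'+B$ modulo $M/p$ is the same for all slabs $A'$. Since $A+B$ covers $\ZZ_{M/p}$ exactly $p$ times, the second claim follows.
\end{proof}

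\begin{lemma}\label{lift}
Suppose that $p^j\nmid s$ and that $\Phi_s$ divides every $p^j$-slab of a finite set $E$. Then $\Phi_s$ and $\Phi_{\lcm(s,p^j)}$ divide $E$.
\end{lemma}

\begin{proof}
The first claim follows by adding $p$ slabs. Write a primitive $s$-th root of unity as $\zeta\eta$, where $\zeta^{p^{j-1}}=1$ and $\eta$ has order prime to $p$. Let $c_x$ be the sum of $\eta^a$ over $a\in E$ with $a\equiv x\bmod p^j$. Comparing two sets $\Sigma$ that differ in one representative, we get $c_x=c_{x'}$ whenever $x\equiv x'\bmod p^{j-1}$. Hence $\sum_xc_x\xi^x=0$ for $\xi$ of order $p^j$.
\end{proof}

These lemmas recover the theorem of \cite{Pr}: if $A\oplus B=\ZZ_M$, then
\begin{equation}\tag{T2}
\Phi_s|A\ \hbox{ for every $S_A$-product }s>1.
\end{equation}
Indeed, induct on $M$ and let $p^j\|M$. If $p^j\in S_B$, replace $B$ by a slab. Otherwise every slab $A'$ has $S_{A'}=S_A\setminus\{p^j\}$. The case $s=p^j$ is trivial, and in the other cases Lemma \ref{lift} applies to $s$ if $p^j\nmid s$, and to $s/p^j$ if $p^j|s$.

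We need a statement that also detects how $B$ fails to be periodic. Its main point is the bound on $\omega(s)$.

\begin{lemma}\label{key}
Let $A\oplus B=\ZZ_{mN}$, where $(m,N)=1$, $m>1$, and every $q^e\|m$ lies in $S_B$. Suppose that for some $y\in\ZZ_m$,
$$
\beta:=\sum_{W\subset\{q:\,q|m\}}(-1)^{|W|}B_{y+\sum_{q\in W}m/q}\neq0 .
$$
Then there is an $S_A$-product $s|N$ with $\omega(s)\leq\omega(m)$ such that $\Phi_{s'}|A_x$ for all $x\in\ZZ_m$ and all $S_A$-products $s'$ with $s|s'|N$. We may choose $s$ depending only on $B,m,N,y$.
\end{lemma}

\begin{proof}
We induct on $N$. Since $S_A$ is determined by $B$ and $mN$, the choice among the following cases does not depend on $A$.

\smallskip\noindent
{\it Case 1: some $p^j\|N$ lies in $S_B$.} Replace $B$ by a slab whose set $\Sigma$ contains the residue of a point where $\beta\neq0$. Reduction modulo $N/p$ is injective on $\{h\in\ZZ_N:h\bmod p^j\in\Sigma\}$, so the new $\beta$ is nonzero. All $S_A$-products dividing $N$ divide $N/p$, and we conclude by Lemma \ref{slab} and induction.

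\smallskip\noindent
{\it Case 2: some $p^j\|N$ lies in $S_A$, and $\beta$ has nonzero image in $\ZZ[\ZZ_{N/p}]$.} By induction, a single $s$ works for all the tilings $A'\oplus B=\ZZ_{mN/p}$, where $A'$ is a slab. Given $s'$, put $s^*=s'$ if $p^j\nmid s'$, and $s^*=p^{v_p(s)-j}s'$ otherwise. Then $s^*$ is an $S_{A'}$-product with $s|s^*|N/p$, so $\Phi_{s^*}$ divides every slab of $A_x$. By Lemma \ref{lift}, $\Phi_{s'}|A_x$.

\smallskip\noindent
{\it Case 3: every $p^j\|N$ lies in $S_A$, and $\beta$ has zero image in each $\ZZ[\ZZ_{N/p}]$.} This includes $N=1$. We show that $s=N$ works.

For $q^e\|m$ and a function $f$ on $\ZZ_m\times\ZZ_N$, let $\tau_qf(z,h)$ be $f(z+m/q,h)$ if $z\equiv y\bmod q^e$, and $f(z,h)$ otherwise. By Lemma \ref{slab} with the factors interchanged, $\tau_q$ maps indicators of complements of $A$ to indicators of complements of $A$. Hence the convolution of $A$ with $\prod_{q|m}(1-\tau_q)1_B$ is zero. The latter function is $\beta$ on $\{y\}\times\ZZ_N$ and zero elsewhere, so $A_x\beta=0$ for all $x$. All characters of order less than $N$ annihilate $\beta$, so some character of order $N$ does not. Thus $\Phi_N|A_x$ for all $x$.

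Let $K\cong\prod_{p|N}\ZZ_p$ be the subgroup of $\ZZ_N$ of order $\rad(N)$. Applying Lemma \ref{slab} once for each $p|N$, we see that $B$ tiles $\ZZ_{mN/\rad(N)}$. So each $B_z$ meets each coset of $K$ at most once, and $\beta$ has at most $2^{\omega(m)}$ nonzero values on a coset. On the other hand, $\beta$ sums to zero along every coordinate line of the coset. A nonzero function with this property on a product of $k$ sets has at least $2^k$ nonzero values, by induction on $k$, since at least two parallel sections are nonzero. Hence $\omega(N)\leq\omega(m)$.
\end{proof}

\section{Product sets and columns}\label{sec-columns}

In this section $A$ is a tile with $0\in A$, $|A|=n\geq2$ and $\diam(A)\leq D$. Let $L=\lcm(S_A)$ and $L_p=p^{v_p(L)}$. Then $L$ is a multiple of $n$ with the same prime factors, and it divides every period of every tiling by $A$.

The \emph{$p^j$-digit} of an integer $z$ is $\lfloor z/p^{j-1}\rfloor\bmod p$. An element of $\ZZ_M$ is specified by freely choosing its digits at the prime powers dividing $M$. The \emph{standard complement} $T^\flat$ of $A$ (cf.\ \cite{CM,LL1}) consists of the integers whose digits at all elements of $S_A$ are zero. If $L|M$, then $T^\flat$ modulo $M$ is the Cartesian product, over $p|M$, of the sets with mask polynomials $\prod_{p^j|M,\,p^j\notin S_A}\Phi_{p^j}$. Its Fourier coefficient at a character of order $s$ is therefore nonzero exactly when $s$ is an $S_A$-product. By (T2), $A\oplus T^\flat=\ZZ$.

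Define the $L$-periodic function $\alpha:\ZZ\to A$ by $z-\alpha(z)\in T^\flat$, so that $\alpha(0)=0$. For $p|n$, let $K_p\subset\ZZ_L$ be the subgroup of order $p$, and put
$$
g_p=\gcd\{\alpha(z+L/p)-\alpha(z):z\in\ZZ\},\qquad C_p=\alpha(K_p),\qquad u_p=\gcd(C_p).
$$
Clearly $g_p|u_p$. We write $\Delta_kf(z)=f(z+k)-f(z)$.

\begin{lemma}\label{lines}
(i) For $k\in K_p$ we have $\Delta_k\alpha\equiv k\bmod L_p$. In particular $|C_p|=p$, $(p-1)u_p\leq D$, and $v_p(pg_p)=v_p(pu_p)=v_p(L)$.

(ii) If $p\neq q$ divide $n$, then $L_q|u_p$ or $g_p|u_q$.
\end{lemma}

\begin{proof}
Write $T^\flat=\prod_pT_p$ in $\ZZ_L=\prod_p\ZZ_{L_p}$. A \emph{$p$-line} is a coset of the factor $\ZZ_{L_p}$, parametrized by reduction modulo $L_p$. A level set $a+T^\flat$ of $\alpha$ either misses a $p$-line or meets it in $a+T_p$. Since $\Phi_{L_p}\nmid T_p$, any $f\in\ZZ[\ZZ_{L_p}]$ for which $fT_p$ is constant must be $K_p$-invariant.

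For (i), the residues of the values of $\alpha$ on the $p$-line through $z$ form a set $E$ with $E\oplus T_p=\ZZ_{L_p}$. Thus $\alpha(z)+k\in E$, and the corresponding level set contains $z+k$.

For (ii), suppose that $L_q\nmid\alpha(k)$ for some $k\in K_p$. The condition $g_p|\alpha$ defines the same subset of $\ZZ_{L_q}$ on the $q$-lines through $0$ and through $k$. Splitting it into level sets on each line, we write it as $E\oplus T_q=E'\oplus T_q$. Here $0\in E$. Also $0\notin E'$, because on the second line the point $0$ is covered by $\alpha(k)+T_q$. Since $1_E-1_{E'}$ is $K_q$-invariant, we get $K_q\subset E\subset E+T_q$. Hence $g_p|u_q$.
\end{proof}

If $(m,N)=1$ and $L|mN$, we write $T^\flat=T'\times T''$ in $\ZZ_m\times\ZZ_N$. Then
\begin{equation}\label{level}
\{z:\alpha(z)\equiv x\bmod m\}=(x+T')\times(A_x\oplus T'').
\end{equation}

\begin{lemma}\label{degree}
For each $p|n$, we have $\Phi_{\lcm(L,g_p)}|A$.
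\end{lemma}

\begin{proof}
Write $\lcm(L,g_p)=mN$, where $m$ is the product of those $q^e\|g_p$ that do not divide $L$. Then $N$ is the product of the $L_q$ with $q\nmid m$, and $p|N$. The sets (\ref{level}) are invariant under translation by $L/p$, so each $A_x\oplus T''$ is invariant under translation by $N/p$. As $\Phi_N\nmid T''$, we get $\Phi_N|A_x$ for all $x$. Hence $\Phi_{mN}|A$.
\end{proof}

\begin{lemma}\label{pair}
Let $A\oplus B=\ZZ_M$, $t|M$ and $\Phi_t\nmid B$. Let $m$ be a product of one or two of the prime powers $q^e\|t$ that do not divide $L$. Then $m|u_p$ for some $p|n$. If $\omega(m)=1$, then $m|g_p$ for some $p|n$.
\end{lemma}

\begin{proof}
If $v_q(M)>v_q(t)$ for some $q|m$, then the highest power of $q$ in $M$ lies in $S_B$. We may then replace $B$ by a slab not divisible by $\Phi_t$, and $M$ by $M/q$. We may thus assume that $M=mN$ with $(m,N)=1$. A character of order $t$ is nontrivial at each $(m/q,0)$, so $\prod_{q|m}\Delta_{(m/q,0)}1_B\neq0$. Let $s$ be given by Lemma \ref{key}. We have $s>1$, since some $A_x$ is nonempty.

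The Fourier transform of $A_x\oplus T''$ is supported on characters whose orders are $S_A$-products not divisible by $s$. Each such order divides $L/p$ for some $p|s$. Also, $L/p$ is a period of $T'$ for each $p|s$. Hence the indicator $f_x$ of the set (\ref{level}) satisfies
$$
\Big(\prod_{p|s}\Delta_{k_p}\Big)f_x=0\quad\hbox{ for all }k_p\in K_p.
$$
If $s$ has just one prime factor $p$, this says that $m|g_p$. Otherwise $\omega(m)=2$ and $s$ has two prime factors $p,r$. For $k\in K_p$ and $k'\in K_r$ we then have $f_0(k)+f_0(k')\geq f_0(0)=1$. So $f_0=1$ on all of $K_p$ or on all of $K_r$, that is, $m|u_p$ or $m|u_r$.
\end{proof}

Now fix a tiling $A\oplus T=\ZZ$, where $T=B\oplus M\ZZ$ has least period $M$. If $\ell^e\|M$, then $M/\ell$ is not a period, so $\Phi_t\nmid B$ for some $t$ with $\ell^e|t|M$ (compare \cite[Lemma 2]{LZ}). Lemma \ref{pair} gives
\begin{equation}\label{common}
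M\ \big|\ \lcm(L,\ g_p:p|n)=\lcm(pg_p:p|n).
\end{equation}
For $p|n$ and a set $J$ of prime factors of $n$, define
$$
R_p=\gcd(M,\lcm(L,u_p)),\qquad M_J=\lcm(L,\ R_r:r\notin J),\qquad w_p=M/M_{\{p\}}.
$$
Then $L|R_p$, $v_p(R_p)=v_p(L)$ and $\lcm(R_p:p|n)=M$. We call $p$ \emph{essential} if $w_p>1$.

Let $\pi:\ZZ_M\to\ZZ_{M/n}$ be the map that deletes the digits at $S_A$ and keeps the other digits, for each prime, in their original order. If $L|R|M$, then $\pi$ maps each class modulo $R$ onto a class modulo $R/n$. Moreover, $\pi$ is injective on $B$. Indeed, if $\pi(b)=\pi(b')$, then $b-b'$ is a difference of two elements of the standard complement of $B$, so $b=b'$.

\begin{lemma}\label{columns}
Let $I$ be a set of essential primes such that $\lcm(g_p,g_q)>2D$ for all distinct $p,q\in I$. Then:

(i) $C_p\subset(R_p/p)\ZZ$ for $p\in I$, $\bigoplus_{p\in I}C_p\subset A$, and $\sum_{p\in I}(1-1/p)R_p\leq D$;

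(ii) there are pairwise disjoint residue classes with moduli $R_p/n$, $p\in I$.

\noindent
In particular, if $I$ consists of all prime factors of $n$, then $(R_p/n)_{p|n}$ is an $n$-system of period $M$ and length at most $D$.
\end{lemma}

\begin{proof}
For $p\in I$, choose a prime $\ell_p|w_p$, and let $m_p$ be the highest power of $\ell_p$ dividing $M$. Then $m_p$ divides neither $L$ nor any $u_r$ with $r\neq p$. By (\ref{common}), $m_p|g_p$.

(i) For $r\neq p$ we have $g_p\nmid u_r$, so $L_r|u_p$ by Lemma \ref{lines}. Thus $\lcm(L,u_p)=pu_p$, and $R_p/p$ divides $u_p$. Let $k\in K_p$ and $k'\in K_q$ for distinct $p,q\in I$. The values of $\Delta_k\Delta_{k'}\alpha$ are divisible by $g_p$ and $g_q$ and are at most $2D$ in absolute value, so they vanish. Hence $\sum_{p\in I}\alpha(k_p)=\alpha(\sum_{p\in I}k_p)\in A$ for all $k_p\in K_p$. This sum is congruent to $k_p$ modulo $L_p$, so it determines each $k_p$. The inequality follows by comparing diameters.

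(ii) The function $\beta_p(z)=1_T(z)-1_T(z+M/\ell_p)$ is nonzero and has mean zero, so it takes the value $1$. Its Fourier transform is supported on characters of orders $t$ with $m_p|t|M$ and $\Phi_t\nmid B$. Suppose that $q^e\|t$, $q\neq\ell_p$ and $q^e\nmid L$. By Lemma \ref{pair}, $m_pq^e|u_r$ for some $r$, and necessarily $r=p$. Thus $t|R_p$, and $\beta_p$ is $R_p$-periodic. Let $Z_p$ be a class modulo $R_p$ on which $\beta_p=1$. Then $Z_p\subset T$.

If $q\in I\setminus\{p\}$, then $m_q\nmid R_p$, so $R_p|M/\ell_q$. For $z\in Z_p$, both $z$ and $z+M/\ell_q$ therefore lie in $T$, so $\beta_q(z)=0$ and $z\notin Z_q$. Since $\pi$ is injective on $B$, the classes $\pi(Z_p)$ are also pairwise disjoint.
\end{proof}

\section{Proof of Theorem \ref{structure}}\label{sec-structure}

We carry out the construction in (i) for an arbitrary $n$. Let $R_p=nQ_p$, $M=\lcm(R_p:p|n)$ and $L=\prod_{p|n}p^{v_p(R_p)}$. By (S2), $L|R_p$ for all $p$. With $\nu_p=v_p(n)$, put
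\begin{equation}\label{generalbox}
A=\bigoplus_{p|n}\left(\frac{R_p}{p}\,[p]\oplus\frac{L}{p^{\nu_p}}\,[p^{\nu_p-1}]\right).
\end{equation}
For squarefree $n$ this is (\ref{box}). Modulo $L$, the $p$-th summand is the subgroup of order $p^{\nu_p}$. So the sum is direct, and $A$ is an $n$-element tile with $\lcm(S_A)=L$.

The map $\pi$ is a bijection from $T^\flat$ modulo $M$ onto $\ZZ_{M/n}$. By (S1), $T^\flat$ therefore contains pairwise disjoint classes $Z_p$ with moduli $R_p$. Each set $A+Z_p$ is invariant under translation by $R_p/p$. Replacing every $Z_p$ by $Z_p+R_p/p$, we get an $M$-periodic set $T$ with $A\oplus T=\ZZ$. The class $Z_p+R_p/p$ consists of exactly those elements of $T$ whose $L_p$-digit is nonzero. Any period of $T$ is a multiple of $L$, so it preserves this class and is a multiple of $R_p$. Hence the least period is $M$, and (i) is proved.

For (ii) we need two estimates. The first is proved by an argument in the style of Kraft's inequality.

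\begin{lemma}\label{disjoint}
If the classes $z_i+Q_i\ZZ$, $1\leq i\leq k$, are pairwise disjoint, then
$$
\rho(Q_1,\dots,Q_k):=\frac{Q_1\cdots Q_k}{\lcm(Q_1,\dots,Q_k)}\geq k^k\exp\big(-O(\sqrt{k\log k})\big).
$$
\end{lemma}

\begin{proof}
We may assume that $k\geq2$ and $\rho\leq k^k$. Consider a prime $\ell$ dividing exactly $c\geq1$ of the $Q_i$. The $\ell$-part $\rho_\ell$ of $\rho$ is at least $\ell^{c-1}$. We choose a random residue $\xi$ modulo $\lcm(Q_i)$ with independent prime power components $\xi_\ell$, and let $\theta_{i\ell}$ be the probability that $\xi_\ell\equiv z_i\bmod \ell^{v_\ell(Q_i)}$.

If $c\leq\ell/2$, take $\xi_\ell=z_i$, with $i$ uniform among the $c$ indices such that $\ell|Q_i$. Then $\prod_i\theta_{i\ell}^{-1}\leq c^c\leq(2c)^{c-1}\leq\rho_\ell$. If $c>\ell/2$, fix $i_0$ maximizing $v_\ell(Q_{i_0})$. Take $\xi_\ell=z_{i_0}$ with probability $1/k$, and choose $\xi_\ell$ uniformly otherwise. Then $\prod_i\theta_{i\ell}^{-1}\leq k(1-1/k)^{1-k}\rho_\ell\leq ek\rho_\ell$.

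Let $j$ be the number of primes of the second kind. Disjointness gives $\sum_i\prod_\ell\theta_{i\ell}\leq1$, so $k^k\leq(ek)^j\rho$ by the AM-GM inequality. Each such prime has $\rho_\ell\geq\ell^{\ell/4}$. Hence $k\log k\geq\frac14\sum_{i\leq j}p_i\log p_i$, and $j\ll\sqrt{k/\log k}$.
\end{proof}

\begin{lemma}\label{size}
Suppose that $D\to\infty$, $d\geq1$, $N\geq P_d$, and $N(D/N)^d\geq H(D)D^{-O(1)}$. Then
$$
d\sim\frac{\log D}{2\log\log D},\qquad N\leq P_d(\log D)^{O(1)}.
$$
In particular $p_d\sim\frac12\log D$, and each of $P_d$, $N$, $d^d$ is $D^{1/2+o(1)}$.
\end{lemma}

\begin{proof}
Recall that $\log P_d\sim p_d\sim d\log d$. The term with index $\lfloor\log D/(2\log\log D)\rfloor$ shows that $\log H(D)\geq(\frac14-o(1))(\log D)^2/\log\log D$. The hypothesis therefore forces $P_d\leq N<D$ and $x:=d\log\log D/\log D\asymp1$. Then $P_d=D^{x+o(1)}$, and the hypothesis gives $x(1-x)\geq\frac14-o(1)$. So $x\to\frac12$. Finally, $H(D)\geq(D/P_d)^dd^{-2d}$ yields $(N/P_d)^d\leq D^{O(1)}$.
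\end{proof}

Let $A\oplus T=\ZZ$ be as in (ii), with $0\in A$ and $d=\omega(n)$. We use the notation of Section \ref{sec-columns}. It suffices to show that Lemma \ref{columns} applies to the set of all prime factors of $n$.

\medskip\noindent
{\it Step 1: the sizes of the parameters.} By Lemma \ref{degree}, $\varphi(\lcm(L,g_p))\leq D$, so $\lcm(L,g_p)\leq D\log D$. Hence (\ref{common}) gives $M\leq L(D/L)^d(\log D)^d$. Since $P_d\leq n\leq D+1$, we have $(\log D)^d\leq D^{O(1)}$. Lemma \ref{size} with $N=L$ now shows that
\begin{equation}\label{sizes}
d\sim\frac{\log D}{2\log\log D},\qquad P_d\leq n\leq L\leq P_d(\log D)^{O(1)}.
\end{equation}
Every $p|n$ satisfies $p\leq p_dL/P_d\leq(\log D)^{O(1)}$.

If $L_q=q$, then $\alpha(z)\equiv z\bmod q$, so $q|g_p$ for all $p\neq q$. The product of the remaining $L_q$ is at most $(L/P_d)^2$. Thus, for some constant $C$,
\begin{equation}\label{almost}
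L/\gcd(L,g_p)\leq(\log D)^C.
\end{equation}
In particular,
$$
w_p\leq R_p/L\leq U:=D(\log D)^C/L=D^{1/2+o(1)}.
$$
By (\ref{common}), $M$ divides the least common multiple of $M_{\{p,q\}}$ and $\lcm(L,g_p,g_q)$. Both are multiples of $L$, so (\ref{almost}) gives
\begin{equation}\label{lcmlarge}
\lcm(g_p,g_q)\geq D^{1/2-o(1)}M/M_{\{p,q\}}.
\end{equation}

\medskip\noindent
{\it Step 2: all but boundedly many primes.} We claim that $(M/L)^2$ divides $\prod_pw_pR_p/L$. To see this, fix $\ell$ and let $e_1\geq e_2$ be the two largest of the numbers $v_\ell(R_p/L)$. Then $v_\ell(M/L)=e_1$ and $\sum_pv_\ell(w_p)=e_1-e_2$, which proves the claim. This computation also shows that the $w_p$ are pairwise coprime.

Our hypothesis on $M$ implies that $M/L\geq U^dD^{-O(1)}$. Hence $\prod_pw_p\geq U^dD^{-O(1)}$. Call $p$ \emph{good} if $w_p\geq D^{1/3}$. As $w_p\leq U$ for all $p$, only $O(1)$ prime factors of $n$ are not good. For distinct good $p,q$ we have $M/M_{\{p,q\}}\geq w_pw_q\geq D^{2/3}$. By (\ref{lcmlarge}), Lemma \ref{columns} applies to any set of good primes.

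\medskip\noindent
{\it Step 3: all primes.} Let $|J|\leq2$, let $I$ be the set of good primes outside $J$, and let $k=|I|=d-O(1)$. Lemma \ref{columns} (i) gives $\prod_{p\in I}R_p\leq(2D/k)^k$. By Lemmas \ref{columns} (ii) and \ref{disjoint},
$$
\lcm(R_p:p\in I)\leq n\left(\frac{2D}{nk^2}\right)^kD^{o(1)}=n(D/n)^kd^{-2d}D^{o(1)}.
$$
Each of the $O(1)$ primes outside $I\cup J$ increases the least common multiple by a factor of at most $U=(D/n)D^{o(1)}$. Therefore
$$
M_J\leq n(D/n)^{d-|J|}d^{-2d}D^{o(1)}\leq H(D)D^{-|J|/2+o(1)}.
$$
Taking $|J|=1$, we get $w_p\geq D^{\epsilon-o(1)}$, so every $p|n$ is essential. Taking $|J|=2$ and using (\ref{lcmlarge}), we get $\lcm(g_p,g_q)\geq D^{1+\epsilon-o(1)}>2D$ for all $p\neq q$. This completes the proof.

\section{Proof of Theorem \ref{unrestricted}}

Let $d=\omega(n)$. The system with all $Q_p=d$, together with Lemma \ref{disjoint}, shows that
\begin{equation}\label{lambda}
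d^d\exp\big(-O(\sqrt{d\log d})\big)\leq\lambda(n)\leq d^{d-1}.
\end{equation}
If $Q$ is an $n$-system of period $M$ and length at most $D$, the numbers $x_p=(1-1/p)ndQ_p/D$ have sum at most $d$. Hence
\begin{equation}\label{amgm}
M\leq\frac{n}{\lambda(n)}\prod_{p|n}Q_p=\kappa(n)D^d\prod_{p|n}x_p\leq\kappa(n)D^d.
\end{equation}

To come close to equality, let $(c_p)$ be an $n$-system attaining $\lambda(n)$. If $d=1$, take $c_p=1$. If $d\geq2$, we lower, for each $\ell$, the largest of the valuations $v_\ell(c_p)$ to the second largest. This preserves $\rho$, (S2), and all pairwise greatest common divisors, hence also (S1). Each $c_p$ now divides the least common multiple of the others, so $\lambda(n)=c_p\,\rho(c_q:q\neq p)$. In particular $c_p\leq d^{d-1}$, so that $\lambda(n)$ is found by a finite search. Lemma \ref{disjoint} gives the better bound $c_p\leq\exp(O(\sqrt{d\log d}))$.

Let $W_p=D/((1-1/p)ndc_p)$. Successively choose $b_p$ to be the largest integer not exceeding $W_p$ that is coprime to $n\prod_qc_q$ and to the $b_q$ already chosen. Iwaniec \cite{Iw} proved that, for an absolute constant $C$, every interval of length $C(\log 2N)^2$ contains an integer coprime to $N$. In both applications below we have $W_p\geq D^{1/2-o(1)}$, and it follows that $b_p=W_p-O((\log D)^4)>0$. Then $(b_pc_p)$ is an $n$-system of length at most $D$, with period
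\begin{equation}\label{near}
\kappa(n)D^d\prod_{p|n}\frac{b_p}{W_p}\geq\big(1-D^{-1/3}\big)\kappa(n)D^d.
\end{equation}

We now prove (i). Since $n/\varphi(n)\leq d+1$, we have $\kappa(n)D^d\leq2n(D/n)^d$. For $n\geq D$ this is at most $2D=\kappa(2)D$, so the maximum $G^*=\max_n\kappa(n)D^{\omega(n)}$ exists. By (\ref{lambda}), $G^*\geq H(D)$. Lemma \ref{size} therefore applies with $N$ equal to a maximizing $n$, and (\ref{lambda}) gives $G^*\leq H(D)\exp(O(\sqrt{\log D}))$. This $n$ is squarefree, because
\begin{equation}\label{rad}
\kappa(n)=\kappa(\rad(n))\,(\rad(n)/n)^{d-1}.
\end{equation}
It also has $W_p=D^{1/2+o(1)}$. By (\ref{near}) and Theorem \ref{structure} (i), $G(D)\geq(1-D^{-1/3})G^*$.

Theorem \ref{structure} (ii) thus applies to any tiling attaining $G(D)$. Together with Theorem \ref{structure} (i), it gives the exact formula, and (\ref{amgm}) gives $G(D)\leq G^*$. Let $A$ be the tile, $n=|A|$, and $Q$ the resulting system. By (\ref{amgm}) and (\ref{rad}), $n$ is squarefree and $\prod_px_p\geq1-D^{-1/3}$. Counting elements, we see that $A$ is a translate of $\bigoplus_pC_p$. By the AM-GM inequality, the length of $Q$ is at least $D-D^{2/3}$, and any $d-1$ of the $x_p$ have product at most $e$. So $x_p\gg1$ for all $p$, and $nQ_p/p\geq D^{1-o(1)}$. If some $C_p$ did not consist of consecutive multiples of $nQ_p/p$, then $\diam(A)$ would be at least $D-D^{2/3}+nQ_p/p>D$. Hence $A$ is a translate of (\ref{box}).

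For (ii), fix $n$. Apply (\ref{generalbox}) to the system $(b_pc_p)$. The corresponding $L$ does not depend on $D$, so the tile has diameter at most $D+O_n(1)$. By (\ref{near}), $G_n(D)\geq(1-o(1))\kappa(n)D^d$.

Conversely, consider a tiling with least period $M=G_n(D)$. If $d=1$, then (\ref{common}) gives $M\leq pu_p\leq pD/(p-1)=\kappa(n)D$. Let $d\geq2$, and recall that $pg_p\leq pu_p\leq2D$. If $\lcm(g_p,g_q)\leq2D$ for some $p\neq q$, then (\ref{common}) gives $M\leq n(2D)^{d-1}$, which is false for large $D$. So $\lcm(g_p,g_q)>2D$ for all $p\neq q$, and in particular $g_p\nmid u_q$. By Lemma \ref{lines}, $R_p|pu_p$ for all $p$. Hence $M_{\{p\}}\leq(2D)^{d-1}<M$, and all primes are essential. Lemma \ref{columns} and (\ref{amgm}) now give $M\leq\kappa(n)D^d$.

\section{Proof of Theorem \ref{restricted}}

The factor $D^{-1/4}$ comes from rounding down to prime powers. The largest power of $\ell$ not exceeding $X$ is $X\ell^{-\{\log X/\log\ell\}}$, where the braces denote the fractional part.

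\begin{lemma}\label{rounding}
If $y\to\infty$ and $Y\sim y$, then $\sum_{\ell\leq y}\{Y/\log\ell\}\log\ell\sim y/2$.
\end{lemma}

\begin{proof}
Let $e(t)=e^{2\pi it}$, and let $\Lambda$ be the von Mangoldt function. By Weyl's criterion, the prime number theorem and dyadic decomposition, it suffices to prove that
$$
\sum_{x<k\leq2x}\Lambda(k)e(Z/\log k)=o(x)\qquad\hbox{when }Z\asymp x.
$$
We use van der Corput's estimate \cite[Theorem 2.2]{GK}: if $|f''|\asymp\mu$ on an interval of length at most $U$, where $U\geq1$, then the sum of $e(f(k))$ over that interval is $O(U\mu^{1/2}+\mu^{-1/2})$.

Apply Vaughan's identity \cite[Section 13.4]{IK} with both parameters equal to $x^{1/5}$. It expresses our sum through $O(\log^2x)$ sums
$$
\sum_{\substack{a\asymp U,\ b\asymp V\\ x<ab\leq2x}}\xi_a\eta_b\,e(Z/\log(ab)),\qquad UV\asymp x,\quad|\xi_a|,|\eta_b|\leq x^{o(1)},
$$
over dyadic ranges, in which either $U\ll x^{2/5}$ and $\eta_b$ is $1$ or $\log b$, or else $U,V\gg x^{1/5}$.

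In the first case, the second derivative of the phase in $b$ is $Zb^{-2}\psi(\log(ab))$, where $\psi(t)=t^{-2}+2t^{-3}$. By partial summation, the sum over $b$ is at most $x^{1/2+o(1)}$, for a total of $x^{9/10+o(1)}$.

In the second case, split the range of $b$ into blocks of length $h=x^{1/10}$, and apply Cauchy-Schwarz in $a$ on each block. For $b\neq b'$ in one block, the second derivative in $a$ of $Z/\log(ab)-Z/\log(ab')$ has absolute value
$$
Za^{-2}\,|\psi(\log(ab))-\psi(\log(ab'))|\asymp\frac{|b-b'|}{U\log^3x}.
$$
The corresponding sum over $a$ is at most $(Uh)^{1/2}x^{o(1)}$. So a block contributes at most
$$
x^{o(1)}U^{1/2}\big(Uh+h^2(Uh)^{1/2}\big)^{1/2}\leq Uh\,x^{-1/40+o(1)},
$$
and the total is at most $x^{39/40+o(1)}$.
\end{proof}

For the lower bound, let $d$ attain the maximum in $H(D)$, and put $n=P_d$ and $X=D/(d^2n)$. By Lemma \ref{size}, $\log X\sim p_d\sim\frac12\log D$. Let $y_i$ be the largest power of $p_i$ not exceeding $X$, and set
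\begin{equation}\label{cyclic}
Q_{p_i}=d\,y_{i+1}\quad(1\leq i\leq d),\qquad y_{d+1}:=y_1.
\end{equation}
Condition (S1) holds because all $Q_p$ are multiples of $d$, and (S2) holds because $p_i\nmid y_{i+1}$. The length is at most $nd^2X=D$, and all prime factors of the $Q_p$ divide $n$. By Theorem \ref{structure} (i) and Lemma \ref{rounding},
$$
F(D)\geq nd\,y_1\cdots y_d=nX^d\exp\big(-(\tfrac12+o(1))p_d\big)=H(D)D^{-1/4+o(1)}.
$$

Theorem \ref{structure} (ii) therefore applies to a tiling with $M=F(D)$, and the exact formula follows. For the upper bound, let $Q$ be the resulting $n$-system, and redefine $d=\omega(n)$ and $X=D/(d^2n)$. The estimates (\ref{sizes}) hold. For each $p|n$ there is a prime $\ell_p$ whose valuation in $Q_p$ is larger than in any other $Q_q$. These primes are distinct and divide $M$, so they are exactly the prime factors of $n$. Write $Q_p=a_pc_p$, where $a_p$ is a power of $\ell_p$ and $\ell_p\nmid c_p$. Then $M=n\prod_pa_p$.

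We claim that for all $k\geq1$,
\begin{equation}\label{count}
\#\{p:c_p\leq k\}\leq k(2\log_2k+1).
\end{equation}
Form a graph on this set by joining $p$ and $q$ if $\ell_p|c_q$ or $\ell_q|c_p$. Every subgraph has average degree at most $2\log_2k$, so the graph can be colored with at most $2\log_2k+1$ colors. Within a color class, $\gcd(Q_p,Q_q)=\gcd(c_p,c_q)$, so the classes $z_p+c_p\ZZ$ are pairwise disjoint. Each has density at least $1/k$, and (\ref{count}) follows.

Let $\log^+=\max(\log,0)$. Ordering the $c_p$ by size and using (\ref{count}), we get
$$
\sum_p\log^+(d/c_p)\leq\log(d^d/d!)+d\log(2\log_2d+1)\ll d\log\log d.
$$
The length bound gives $\sum_pndQ_p/D\leq2d$. Since $a_p/X=(ndQ_p/D)(d/c_p)$, it follows that
\begin{equation}\label{excess}
\sum_p\log^+(a_p/X)\ll d\log\log d=o(\log D).
\end{equation}
Put $X'=X\exp(\sqrt{\log d})$ and $E=\{\ell_p:a_p\leq X'\}$. By (\ref{excess}), $|E|=d-o(d)$. If $j$ prime factors of $n$ exceed $p_d$, then $n/P_d\geq\prod_{i\leq j}(1+i/p_d)\geq\exp(j^2/(4p_d))$, so $j=o(d)$ by (\ref{sizes}). Thus $E$ contains all but $o(d)$ of the first $d$ primes. We bound $a_p$ by the largest power of $\ell_p$ not exceeding $X'$ if $\ell_p\in E$, and use (\ref{excess}) for the other $p$. By Lemma \ref{rounding},
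\begin{align*}
\sum_p\log a_p&\leq d\log X'-\sum_{\ell\in E}\left\{\frac{\log X'}{\log\ell}\right\}\log\ell+o(\log D)\\
&\leq d\log X-\big(\tfrac14-o(1)\big)\log D.
\end{align*}
Since $nX^d\leq H(D)$, we conclude that $M\leq H(D)D^{-1/4+o(1)}$.

\bigskip\noindent
{\bf Remark:} For any fixed $d\geq2$, the system (\ref{cyclic}) has period at least $(D/(d^2P_d))^d$. So the bound $M\leq(2D)^{\omega(|A|)}$, from which (\ref{LZ}) is derived in \cite{LZ}, has the correct exponent. Already for $|A|=6$ we get $M\gg D^2$, with $M$ divisible by no primes other than $2$ and $3$.

\section{The common period of all tilings by one tile}\label{sec-common}

The divisibility (\ref{common}) is best possible for each individual tile. When $|A|$ is a prime power, an equivalent formula is given in \cite[Theorem 1.1]{HWWZ}.

\begin{theorem}
Let $A$ be a tile with $|A|=n\geq2$, and define $g_p$ as in Section \ref{sec-columns}. The least positive integer that is a period of every tiling by $A$ is $\lcm(pg_p:p|n)$.
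\end{theorem}

\begin{proof}
By (\ref{common}), it suffices to find, for each $p|n$, a tiling with least period $\lcm(L,g_p)$. Write this number as $mN$, as in the proof of Lemma \ref{degree}. We saw there that each $A_x\oplus T''$ is invariant under translation by $N/p$. Hence we still have a tiling after replacing the subset $\{0\}\times T''$ of $T^\flat$ by $\{0\}\times(T''+N/p)$. The moved points are the only ones with a nonzero $L_p$-digit. Every period of the new tiling is a multiple of $L$, so it preserves the set of moved points and is also a multiple of $m$. The least period is therefore $\lcm(L,m)=mN$.
\end{proof}

\end{document}
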